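\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
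\theoremstyle{remark}
\newtheorem*{remark*}{\bf Remark}

\begin{document}

\title[Toeplitz matrices of the zeta function]{Spectral asymptotics for the truncated Toeplitz matrices of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_N$ be the $N\times N$ multiplicative Toeplitz matrix with the symbol $\zeta(\sigma+s)$. For every real $\sigma$ we find an asymptotic formula for its singular values $s_j(T_N)$, uniform in the whole range $j=o(N)$. On the critical line it reads
$$
s_j^2(T_N)\sim c_*\inf_{\tau>1}\,(N/j)^{\tau-1}\zeta(\tau)\norm{E(\tfrac12,\tau)},
$$
where $E(\sigma,\tau)$ are the LCM matrices of Hilberdink and Pushnitski and $0<c_*<1$ is an absolute constant. For $\frac12\leq\sigma<1$, even the order of magnitude of $\norm{T_N}$ was not known. We also prove a Szeg\H{o} limit theorem for the non-F{\o}lner truncation $\{1,\dots,N\}$ and identify the value distribution that governs the spectral measures of $T_NT_N^*$. It is the distribution of modular $L$-functions; for $\sigma=\frac12$ we obtain the log-normal law of Keating and Snaith.
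\end{abstract}

\maketitle

\section{Introduction}\label{sec.1}

\subsection{Main result}
Fix $\sigma\in\bbR$. Multiplication by $\zeta(\sigma+s)$ acts on the first $N$ coefficients of a Dirichlet series through the matrix
\begin{equation}
T_N=\bigl\{(n/m)^{-\sigma}\mathbf 1_{m|n}\bigr\}_{n,m\leq N}.
\label{T}
\end{equation}
We are interested in its singular values $s_1(T_N)\geq\dots\geq s_N(T_N)$. They will be expressed through the LCM matrices
$$
E(\sigma,\tau)=\left\{\frac{n^\sigma m^\sigma}{[n,m]^\tau}\right\}_{n,m=1}^\infty,
\qquad \rho:=\tau-2\sigma,
$$
where $[n,m]$ is the least common multiple. We recall two facts due to Hilberdink and Pushnitski \cite[Theorems 1.1 and 4.1]{HP}, valid when $\rho>0$, $\tau>0$ and $\tau+\rho>1$. First, $E(\sigma,\tau)$ is a compact positive definite operator on $\ell^2(\bbN)$ whose ordered eigenvalues satisfy
\begin{equation}
\lambda_j(E(\sigma,\tau))\sim\varkappa(\sigma,\tau)j^{-\rho},\quad j\to\infty,
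\label{HP}
\end{equation}
with $\varkappa(\sigma,\tau)>0$. Second, its norm is the product over primes of the norms of
$E_p(\sigma,\tau)=\{p^{\sigma(k+l)-\tau\max\{k,l\}}\}_{k,l=0}^\infty$.

For $\sigma\geq\frac12$, $\rho>0$ and $\tau=2\sigma+\rho$, put
\begin{equation}
\Lambda_p(\rho)=\frac{\norm{E_p(\sigma,\tau)}}{1-p^{-\tau}},\qquad
\Lambda(\rho)=\prod_p\Lambda_p(\rho),\qquad
\Phi_\sigma(x)=\inf_{\rho>0}x^\rho\Lambda(\rho).
\label{Phi}
\end{equation}
Thus $\Lambda(\rho)=\zeta(\tau)\norm{E(\sigma,\tau)}$.

\begin{theorem}\label{thm1}
Let $\sigma\in\bbR$ be fixed. The following relations hold as $N/j\to\infty$, uniformly in $j\geq1$.
\begin{enumerate}[\rm (i)]
\item If $\sigma>\frac12$, then
$$
s_j^2(T_N)=(1+o(1))\,\Phi_\sigma(N/j).
$$
\item If $\sigma=\frac12$, then
$$
s_j^2(T_N)=(c_*+o(1))\,\Phi_{1/2}(N/j),
$$
where the constant $c_*$, defined by \eqref{cstar} below, satisfies $0<c_*<1$.
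\item If $\sigma<\frac12$, then
$$
s_j^2(T_N)=(1+o(1))\,\frac{N^{1-2\sigma}}{1-2\sigma}\,\lambda_j(E(\sigma,1)).
$$
\end{enumerate}
Moreover, for $\sigma\geq\frac12$ one has $s_j^2(T_N)\leq\Phi_\sigma(N/j)$ for all $1\leq j\leq N$.
\end{theorem}

Thus, to the left of the critical line the large singular values follow the spectrum of one LCM matrix. On the line and to the right of it they follow the top eigenvalue of a family of such matrices, and they obey the scaling law
$$
s_j(T_N)\sim\norm{T_{\lfloor N/j\rfloor}},\quad N/j\to\infty .
$$
The same proof describes the bottom of the spectrum.

\begin{theorem}\label{thm2}
Let $\sigma\geq\frac12$. Define $\widetilde\Phi_\sigma$ as in \eqref{Phi}, replacing $\Lambda_p(\rho)$ by the norm of the Jacobi matrix with diagonal entries $1$ and $(1+p^{-2\sigma})p^{-\rho k}$, $k\geq1$, and off-diagonal entries $p^{-\sigma-\rho(k+1/2)}$, $k\geq0$. Then parts {\rm(i)} and {\rm(ii)} of Theorem~\ref{thm1} hold with $s_{N+1-j}^{-2}(T_N)$ and $\widetilde\Phi_\sigma$ in place of $s_j^2(T_N)$ and $\Phi_\sigma$. The constant $c_*$ is unchanged.
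\end{theorem}

The range $j\asymp N$ is described by a limiting distribution (Theorem~\ref{thm3}), and the link with value distribution is given by Theorem~\ref{thm4}. We do not treat the smallest singular values for $\sigma<\frac12$, and we do not know a closed form for $c_*$.

\subsection{The resonance method and related literature}
Interest in $T_N$ comes from the large values of $\zeta$. For $\sigma=\frac12$, the extremal problem in Soundararajan's resonance method asks for the numerical radius of $T_N$, which lies between $\frac12\norm{T_N}$ and $\norm{T_N}$. His result \cite[Theorem 2.1]{S} amounts to
$$
\log\norm{T_N}=\sqrt{\frac{\log N}{\log\log N}}+O\Bigl(\frac{\sqrt{\log N}}{\log\log N}\Bigr).
$$
Theorem~\ref{thm1}(ii) with $j=1$ determines $\log\norm{T_N}$ up to $o(1)$, and hence the optimum in Soundararajan's problem up to a factor of two. Hilberdink \cite{H1} studied $\norm{T_N}$ on other vertical lines and showed, among other things, that $\log\norm{T_N}\asymp(\log N)^{1-\sigma}/\log\log N$ for $\frac12<\sigma<1$. In Section~\ref{sec.size} we extract the constant in this relation from Theorem~\ref{thm1}(i). We are not aware of earlier asymptotic results on the other singular values for $\frac12\leq\sigma\leq1$.

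For $\sigma<\frac12$ and \emph{fixed} $j$, part (iii) is due to Hilberdink \cite{H2} when $\sigma<\frac14$ and to Hilberdink and Pushnitski \cite{HP} in general. Here only the uniformity in $j$ is new. Its proof also settles a conjecture of \cite{HP} on convergence in Schatten classes; see Corollary~\ref{cr.schatten}.

The best known lower bounds for the maximum of $\zeta$ on the critical line \cite{BS,BT}, building on \cite{A}, use index sets other than $\{1,\dots,N\}$. That is a different extremal problem, and our results do not improve those bounds.

\subsection{Key ideas of the proof}\label{sec.key}
Since $T_N$ is lower triangular, $A_N:=T_NT_N^*$ is the truncation of a fixed infinite matrix $A$. Let $S$ be the shift $e_k\mapsto e_{k+1}$ on $\ell^2(\bbZ_+)$, $\bbZ_+=\{0,1,\dots\}$. For $n=\prod p^{k_p}$ and $m=\prod p^{l_p}$ we have
\begin{equation}
[A]_{n,m}=\sum_{d|(n,m)}\Bigl(\frac{d^2}{nm}\Bigr)^{\sigma}=\prod_p[A_p]_{k_p,l_p},
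\qquad A_p=t_pt_p^*,\quad t_p=(I-p^{-\sigma}S)^{-1}.
\label{A}
\end{equation}
The cutoff $n\leq N$ destroys this tensor structure. Replacing the cutoff by the weight $(N/n)^\rho$ restores it, produces the LCM matrices, and gives the upper bound $\Phi_\sigma(N/j)$. Rankin's trick and multiplicative test vectors already appear in \cite{S}, and the prime-by-prime spectral analysis is modelled on \cite{HP}. The main task is to find exactly what the replacement loses, as Hildebrand and Tenenbaum \cite{HT} did for the number of smooth integers.

The top eigenvector of the weighted matrix defines a random integer $n$. For $\sigma>\frac12$ the variance of $\rho\log n$ tends to zero as $\rho\to0$, and nothing is lost. For $\sigma=\frac12$ this variance tends to infinity. In that case we split the primes at $y=e^{\eta/\rho}$. For small $\eta$, the primes below $y$ account for almost all of the variance, but their contribution to $\rho\log n$ changes little under one application of the matrix. This allows us to localise it at a small cost. The primes above $y$ do feel the cutoff, and they have a scaling limit which produces $c_*$. The matching upper bound, for all $j$ at once, comes from $\Tr A_N^k$ with $k=1/\rho$. There we separate the two ranges of primes by H\"older's inequality for traces, in the manner of the chessboard estimates of \cite{FL}.

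\subsection{The structure of the paper}
Section~\ref{sec.2} contains the Szeg\H{o}-type theorems and is independent of what follows it. In Section~\ref{sec.3} we study the factor attached to one prime. Theorems~\ref{thm1} and \ref{thm2} are proved in Section~\ref{sec.4} for $\sigma\neq\frac12$ and in Section~\ref{sec.5} for $\sigma=\frac12$.

An integer is called \emph{$y$-smooth} if all its prime factors are $\leq y$, and \emph{$y$-rough} if all are $>y$; the number $1$ is both. Truncation parameters may be real. The Schatten classes are denoted by $\bS_q$.

\section{Szeg\H{o}-type theorems and value distribution}\label{sec.2}

\subsection{The natural truncation}
For $\varphi:\bbQ_+\to\bbC$, let $T_N(\varphi)=\{\varphi(n/m)\}_{n,m\leq N}$. If $\{1,\dots,N\}$ is replaced by a multiplicative F{\o}lner sequence of index sets, the Szeg\H{o} limit theorem holds in its classical form \cite{Bedos,NP}. Nikolski and Pushnitski \cite{NP} showed that this form fails for $\{1,\dots,N\}$, and left open the existence of a limiting distribution in that case. We denote by $T_x^{\leq y}(\varphi)$ the submatrix indexed by the $y$-smooth integers up to $x$.

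\begin{theorem}\label{thm3}
Assume that for every $K>1$
\begin{equation}
\sum_{(a,b)=1,\ 1/K\leq a/b\leq K}\frac{\abs{\varphi(a/b)}^2}{\max\{a,b\}}<\infty.
\label{cond}
\end{equation}
Then there is a probability measure $\sm_\varphi$ such that for all bounded continuous $g$,
$$
\lim_{N\to\infty}\frac1N\Tr g(\abs{T_N(\varphi)})=\int g\,d\sm_\varphi
=\lim_{y\to\infty}\prod_{p\leq y}\Bigl(1-\frac1p\Bigr)\int_1^\infty\Tr g(\abs{T_x^{\leq y}(\varphi)})\frac{dx}{x^2}.
$$
If the matrices are Hermitian, the same statement holds without the absolute values.
\end{theorem}

Condition \eqref{cond} holds for every $\varphi\in\ell^2(\bbQ_+)$, and so for all bounded symbols. It also holds for every $\varphi$ supported on $\bbN$, and so for \eqref{T} with any $\sigma$.

\subsection{The spectral measures of $T_NT_N^*$}
We return to \eqref{T}. Let $\sm_{N,n}$ be the spectral measure of $A_N=T_NT_N^*$ at the $n$th basis vector:
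$$
\int g\,d\sm_{N,n}=[g(A_N)]_{n,n}.
$$
These are probability measures, and their sum over $n\leq N$ is the counting measure of the numbers $s_j^2(T_N)$.

Let $\theta_p$ be independent random angles with the Sato--Tate law $\frac2\pi\sin^2\theta\,d\theta$ on $[0,\pi]$. Put
$$
U_n=\prod_{p^k\Vert n}\frac{\sin(k+1)\theta_p}{\sin\theta_p},\qquad
L_y=\prod_{p\leq y}(1-2p^{-\sigma}\cos\theta_p+p^{-2\sigma})^{-1}.
$$
For $\sigma>\frac12$, the products $L_y$ converge almost surely to a limit $L$.

\begin{theorem}\label{thm4}
\begin{enumerate}[\rm (i)]
\item Let $\sigma>\frac12$. For every bounded continuous $g$,
$$
\int g\,d\sm_{N,n}=\bbE\bigl[g(L)U_n^2\bigr]+o(1),\quad N/n\to\infty.
$$
\item Let $\sigma=\frac12$, $0<\eps<1$ and $\xi\in\bbR$. As $N\to\infty$, uniformly in $n\leq N^{1-\eps}$,
$$
\sm_{N,n}\Bigl\{\lambda:\frac{\log\lambda+\frac12\log\log N}{\sqrt{\log\log N}}>\xi\Bigr\}\to
\Psi(\xi):=\frac1{\sqrt{2\pi}}\int_\xi^\infty e^{-z^2/2}dz.
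$$
\end{enumerate}
\end{theorem}

\subsection{Discussion}
In \cite[Section 2.4]{HP} the singular values of $T_N$ are compared with the values of $\zeta(\sigma+it)$, and the two distributions are found to disagree for $\sigma<0$. Theorem~\ref{thm4} identifies the right object of comparison for $\sigma\geq\frac12$.

Let $f$ be a newform of weight $2$ and prime level $q$, chosen at random with the harmonic weights. For $\frac12<\sigma<1$, the value $L(\sigma,f)$ converges in law to $L$ as $q\to\infty$; see \cite[Theorem 2.1]{K}. Hence $\sm_{N,1}$ converges to the limiting distribution of $L(\sigma,f)$. The law in part (ii) is the one conjectured by Keating and Snaith \cite{KS} for central values in even orthogonal families, with $N$ in the role of the conductor. It differs from Selberg's law for $\log\abs{\zeta(\frac12+it)}^2$, $t\leq N$, which has mean zero and variance $2\log\log N$.

\subsection{Proof of Theorem~\ref{thm3}}
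Suppose first that the matrices are Hermitian. Let $\varphi_y$ agree with $\varphi$ on ratios of $y$-smooth integers and vanish elsewhere. Sorting the indices by their $y$-rough part $b$, we see that $T_N(\varphi_y)$ is the orthogonal sum of the matrices $T^{\leq y}_{N/b}(\varphi)$. The function $G(x)=\Tr g(T_x^{\leq y}(\varphi))$ is a step function bounded by a constant times a power of $\log 2x$. Therefore
$$
\frac1N\Tr g(T_N(\varphi_y))=\frac1N\sum_{\substack{b\leq N\\ b\ y\text{-rough}}}G(N/b)\to\prod_{p\leq y}\Bigl(1-\frac1p\Bigr)\int_1^\infty G(x)\frac{dx}{x^2}.
$$
So the eigenvalue distribution of $T_N(\varphi_y)$ converges to a probability measure.

The L\'evy distance between the eigenvalue distributions of two Hermitian $N\times N$ matrices with difference $\Delta$ is at most $N^{-1}\rank\Delta$, and also at most $(N^{-1}\norm{\Delta}_{\bS_2}^2)^{1/3}$; see \cite[Appendix A]{BaiS}. In $T_N(\varphi)-T_N(\varphi_y)$, the rows and columns with index $\leq N/K$ form a matrix of rank at most $2N/K$. A reduced fraction $a/b$ occurs as $n/m$ at most $N/\max\{a,b\}$ times. So the squared Hilbert--Schmidt norm of the remainder is at most $N$ times the part of \eqref{cond} in which $ab$ is not $y$-smooth. Taking first $K$ and then $y$ large, we see that the distributions for $\varphi_y$ approach those for $\varphi$ uniformly in $N$. Since the L\'evy metric is complete, the claim follows. For singular values, apply the same argument to the matrices $\left(\begin{smallmatrix}0&T_N(\varphi)\\ T_N(\varphi)^*&0\end{smallmatrix}\right)$. \qed

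\subsection{Proof of Theorem~\ref{thm4}}
The functions $U_n$ are orthonormal and satisfy the Hecke relations $U_mU_n=\sum_{d|(m,n)}U_{mn/d^2}$. In the basis $\{U_{p^k}\}_{k\geq0}$, multiplication by $2\cos\theta_p$ has the matrix $S+S^*$. On the other hand, $S^*S=I$ gives
$$
A_p^{-1}=(I-p^{-\sigma}S^*)(I-p^{-\sigma}S)=(1+p^{-2\sigma})I-p^{-\sigma}(S+S^*).
$$
By \eqref{A}, it follows that
\begin{equation}
[A_N]_{n,m}=\bbE[L_NU_nU_m],\quad n,m\leq N.
\label{ST}
\end{equation}
Write $\bbE_n[\,\cdot\,]=\bbE[\,\cdot\,U_n^2]$. Under $\bbE_n$, the variables $U_p=2\cos\theta_p$ are still independent and symmetric.

\emph{Step 1: two inequalities.} For $t>0$, the spectral theorem gives
$$
G(t):=\int\frac{\lambda}{\lambda+t}\,d\sm_{N,n}(\lambda)=\min_{v\in\bbR^N}\bigl(\norm{v-e_n}^2+t^{-1}\jap{A_Nv,v}\bigr).
$$
Identify $v$ with $\sum v_mU_m$. Using \eqref{ST} and minimising pointwise, we get
\begin{equation}
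G(t)\geq\bbE_n\frac{L_N}{L_N+t}.
\label{G1}
\end{equation}
Next, let $y\leq N$, and let $F$ be a real linear combination of the $U_m$ with $y$-smooth $m\leq N/n$. By the Hecke relations, $v=FU_n$ is admissible. Since $[A_p]_{k,k}\leq(1-p^{-2\sigma})^{-1}$, independence yields
\begin{equation}
G(t)\leq\bbE_n(1-F)^2+\frac{\Pi}{t}\,\bbE_n[F^2L_y],\qquad \Pi=\prod_{y<p\leq N}(1-p^{-2\sigma})^{-1}.
\label{G2}
\end{equation}

\emph{Step 2: part} (i). Fix $y$ and let $F$ be a polynomial in the variables $\cos\theta_p$, $p\leq y$, uniformly close to $t/(L_y+t)$. It is admissible once $N/n$ is large, and \eqref{G2} gives
$$
G(t)\leq\Pi\,\bbE_n\frac{L_y}{L_y+t}+o(1).
$$
As $y\to\infty$, we have $\Pi\to1$ and $\bbE_n(\log L-\log L_y)^2\to0$, uniformly in $N$ and $n$. Together with \eqref{G1}, this shows that $G(t)=\bbE_n[L/(L+t)]+o(1)$ for every $t>0$. The laws of $L$ under $\bbE_n$ form a tight family. Passing to subsequences and using the continuity theorem for Stieltjes transforms, we obtain (i).

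\emph{Step 3: the Euler product for $\sigma=\frac12$.} Put $\ell=\log\log N$, $d=\lceil\ell^6\rceil$ and $y=N^{\eps/d}$, so that $\log\log y=\ell+O(\log\ell)$ and $\Pi\ll_\eps\ell^6$. For $x\in\{y,N\}$ write
$$
\log L_x=Z_x+W_x,\qquad Z_x=\sum_{p\leq x}\frac{U_p}{\sqrt p},\qquad W_x=\sum_{p\leq x}\frac{\cos2\theta_p}{p}+O(1).
$$
We have $\bbE_nU_p^2=1$ for $p\nmid n$ and $\bbE_nU_p^2=2$ for $p|n$. Also $\cos2\theta_p=\frac12U_p^2-1$ and $\sum_{p|n}1/p\ll\log\ell$. Hence, uniformly in $n$, the variable $Z_x/\sqrt\ell$ is asymptotically standard normal, $W_x$ has bounded variance, and both $\bbE_nW_x$ and $\log\bbE_ne^{W_x}$ equal $-\frac12\ell+O(\log\ell)$. We also note that $\bbE_nL_y^2\leq e^{O(\ell)}$. From now on let
$$
t=\exp(-\tfrac12\ell+\xi\sqrt\ell).
$$
Then \eqref{G1} gives $G(t)\geq\Psi(\xi)-o(1)$.

\emph{Step 4: the upper bound.} We take $F$ to be a polynomial in $Z_y$, in the spirit of \cite{RS}. Let
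$$
h(z)=(1+e^{z-z_0})^{-1},\qquad z_0=\xi\sqrt\ell-\ell^{1/4}.
$$
This function is analytic and bounded by $1$ in the strip $\abs{\operatorname{Im}z}\leq\pi/2$. By Bernstein's approximation theorem, there is a real polynomial $P$ of degree at most $d$ with $\abs{P-h}\ll\ell^4(1+\ell^{-4})^{-d}\ll e^{-\ell^2/3}$ on $[-\ell^4,\ell^4]$. Outside this interval, the extremal property of Chebyshev polynomials gives $\abs{P(z)-h(z)}\leq3(2\abs z/\ell^4)^d$. By Khinchin's inequality,
$$
\bbE_n(2Z_y/\ell^4)^{4d}\leq(Cd\ell^{-7})^{2d}\leq e^{-d}
$$
for large $N$. Therefore $F=P(Z_y)$ satisfies $(\bbE_n(F-h(Z_y))^4)^{1/4}\ll e^{-\ell^2/3}$. It is admissible, since $y^d\leq N/n$. By \eqref{G2} and the Cauchy--Schwarz inequality,
$$
G(t)\leq\bbE_n(1-h(Z_y))^2+\frac{2\Pi}t\,\bbE_n[h(Z_y)^2L_y]+o(1).
$$
The first term tends to $\Psi(\xi)$. Since $h(z)^2\leq e^{z_0-z}$, the second is at most $\exp(-\ell^{1/4}+O(\log\ell))$. Thus $G(t)\to\Psi(\xi)$ for every $\xi$. Finally, $\lambda/(\lambda+t)$ differs from $\mathbf 1_{\lambda>t}$ by at most $e^{-\abs{\log(\lambda/t)}}$. Applying the result with $\xi\pm\delta$ and letting $\delta\to0$, we obtain (ii). \qed

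\section{Spectral analysis of the local factors}\label{sec.3}

\subsection{Preliminaries}
From now on $\sigma\geq\frac12$, except in Section~\ref{sec.left}. The inverse of \eqref{T} has the entries $\mu(n/m)(n/m)^{-\sigma}\mathbf 1_{m|n}$, and conjugation by the Liouville function turns $\mu$ into $\mu^2$. So Theorem~\ref{thm2} concerns the largest singular values of the matrix with the coefficients $\mu^2(n)n^{-\sigma}$. To prove both theorems at once, we let $T_N$ denote either this matrix or \eqref{T}. Accordingly,
$$
t_p=I+rS\quad\text{or}\quad t_p=(I-rS)^{-1},\qquad r:=p^{-\sigma}\leq2^{-1/2}.
$$
In both cases $A_N=T_NT_N^*$ is a truncation of the product matrix $A$ built from $A_p=t_pt_p^*$ as in \eqref{A}, and
\begin{equation}
\begin{gathered}
[A_p]_{0,0}=1,\qquad [A_p]_{0,1}=r,\qquad [A_p]_{k,k+1}>0,\\
0\leq[A_p]_{k,l}\leq2r^{\abs{k-l}},\qquad \norm{A_p-I}\ll r.
\end{gathered}
\label{Ap}
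\end{equation}
For $\rho>0$ put
$$
u=\rho\log p,\qquad \calN=\diag(0,1,2,\dots),\qquad H=u\calN,\qquad B_p=e^{-H/2}A_pe^{-H/2}.
$$
The operator $B_p$ is positive and of trace class. Implied constants in this section are absolute.

\subsection{Eigenvalue estimates}
\begin{lemma}\label{lma.ev}
The eigenvalues $\lambda_0(B_p)\geq\lambda_1(B_p)\geq\cdots$ satisfy
$$
\lambda_0(B_p)=\Lambda_p(\rho),\qquad\lambda_k(B_p)\leq p^{-\rho k}\Lambda_p(\rho).
$$
\end{lemma}
\begin{proof}
The operator $B_p$ has the same eigenvalues as $C=t_p^*e^{-H}t_p$. For $t_p=(I-rS)^{-1}$, summing a geometric series gives $C=(1-p^{-\tau})^{-1}E_p(\sigma,\tau)$. For $t_p=I+rS$, the matrix $B_p$ is the Jacobi matrix of Theorem~\ref{thm2}. This proves the first claim. Since $t_p$ commutes with $S$, we have $(S^*)^kCS^k=p^{-\rho k}C$. The range of $S^k$ has codimension $k$, so the second claim follows from the min-max principle.
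\end{proof}

We write $\Lambda_p$ for $\Lambda_p(\rho)$ and note that $1\leq\Lambda_p\leq\norm{A_p}=1+O(r)$.

\subsection{The top eigenvector}
By \eqref{Ap} and the Perron--Frobenius theorem, $\Lambda_p$ is a simple eigenvalue with a positive unit eigenvector $\omega_p$. Define a pair of random variables by
$$
\bbP(Y_p=uk,\ Y_p'=ul)=\Lambda_p^{-1}\omega_p(k)[B_p]_{k,l}\,\omega_p(l).
$$
Each of $Y_p$, $Y_p'$ takes the value $uk$ with probability $\omega_p(k)^2$. Pairs attached to different primes are taken to be independent.

\begin{lemma}\label{lma.mom}
We have
$$
\bbE Y_p\ll\min\{r,r^2/u\},\quad \bbE Y_p^2\ll r^2,\quad \bbE Y_p^3\ll r^2(r+u),\quad \bbE(Y_p-Y_p')^2\ll r^2u.
$$
Moreover, $\bbE Y_p^2\to0$ as $\rho\to0$ for each fixed $p$.
\end{lemma}
\begin{proof}
Write $\omega=\omega_p$. The eigenvalue equation reads $\Lambda_pe^{H/2}\omega=A_pe^{-H/2}\omega$. Since $\Lambda_p\geq1$, we have, entry by entry,
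$$
0\leq H\omega\leq(\Lambda_pe^{H/2}-e^{-H/2})\omega=(A_p-I)e^{-H/2}\omega.
$$
Hence $\bbE Y_p^2=\norm{H\omega}^2\ll r^2$. The bound for $\bbE Y_p$ follows, because $Y_p\leq Y_p^2/u$. By \eqref{Ap} and the Schur test, the commutator $HA_p-A_pH$ has norm $O(ur)$. Multiplying the last display by $H$, we get
$$
\norm{H^2\omega}\ll ur+r\norm{H\omega}\ll r(u+r),
$$
which bounds $\bbE Y_p^3=\jap{H^2\omega,H\omega}$.

The matrix $\{(k-l)^2[A_p]_{k,l}\}$ has norm $O(r)$, and its $(0,0)$ entry vanishes. Let $\omega^\perp$ be the restriction of $\omega$ to $k\geq1$. Then
$$
\bbE(Y_p-Y_p')^2\ll u^2r\norm{\omega^\perp}\leq ur\norm{H\omega}\ll ur^2.
$$
Finally, $\bbE e^{Y_p}=\norm{e^{H/2}\omega}^2\leq\norm{A_p}^2/\Lambda_p^2$. As $\rho\to0$, we have $B_p\to A_p$ strongly, and so $\Lambda_p\to\norm{A_p}$. Thus $\frac12\bbE Y_p^2\leq\bbE e^{Y_p}-1\to0$.
\end{proof}

\begin{lemma}\label{lma.top}
If $\delta:=r/\min\{u,1\}$ is sufficiently small, then
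$$
\Lambda_p=1+\frac{r^2}{e^u-1}(1+O(\delta)).
$$
If in addition $u\leq1$, then $\Var Y_p\gg r^2$.
\end{lemma}
\begin{proof}
As in \cite[Lemma 3.3]{HP}, we split off the zeroth coordinate:
$$
B_p=\begin{pmatrix}1&b^*\\ b&B^\perp\end{pmatrix},\qquad b=re^{-u/2}(e_1+O(r)),\qquad \Lambda_p-B^\perp=I-e^{-H}+O(r),
$$
where the errors are measured in norm. On the coordinates $k\geq1$ we have $I-e^{-H}\geq1-e^{-u}\gg\min\{u,1\}$. Therefore
$$
\frac{\omega^\perp}{\omega(0)}=(\Lambda_p-B^\perp)^{-1}b=\frac{re^{-u/2}}{1-e^{-u}}(e_1+O(\delta)).
$$
The first claim follows from $\Lambda_p=1+\jap{\omega^\perp,b}/\omega(0)$. For $u\leq1$ we get $\omega(0)\gg1$ and $\omega(1)\gg r/u$. Hence $\Var Y_p\geq u^2\omega(0)^2\omega(1)^2\gg r^2$.
\end{proof}

\subsection{Summation over primes}
By Lemma~\ref{lma.top}, the product $\Lambda(\rho)$ converges. We denote its part over $p\leq y$ by $\Lambda_{\leq y}(\rho)$. Since $\Lambda_p$ is a simple eigenvalue of an analytic family, first order perturbation theory gives $(\log\Lambda_p)'(\rho)=-\rho^{-1}\bbE Y_p$. By Lemma~\ref{lma.mom}, the series
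$$
M(\rho):=\frac1\rho\sum_p\bbE Y_p
$$
converges locally uniformly. So $M$ is continuous and $(\log\Lambda)'=-M$. Furthermore,
\begin{equation}
\rho^2M(\rho)\ll\rho\sum_{p\leq\rho^{-2}}\frac1{\sqrt p}+\sum_{p>\rho^{-2}}\frac1{p\log p}\to0,\quad\rho\to0.
\label{M}
\end{equation}
Consequently, for fixed $\eps>0$ and all large $x$ we can choose $\rho=\rho(x)\in(0,1]$ with
\begin{equation}
\rho\log x=\sum_p\bbE Y_p+\eps,\qquad\text{and then}\quad\rho\ll_\eps(\log x)^{-1/2}.
\label{saddle}
\end{equation}

\section{Spectral analysis of $T_N$ off the critical line}\label{sec.4}

The first two subsections apply to all $\sigma\geq\frac12$.

\subsection{The upper bound}
Consider $B=\bigotimes_{p\leq N}B_p$, acting on sequences indexed by the $N$-smooth integers. Its entries are $(nm)^{-\rho/2}[A]_{n,m}$, so by min-max the $j$th largest eigenvalue of $A_N$ is at most $N^\rho$ times that of $B$. By Lemma~\ref{lma.ev}, the eigenvalues of $B$ can be labelled by the $N$-smooth integers so that the one labelled by $n$ is at most $n^{-\rho}\Lambda(\rho)$. Fewer than $j$ of them exceed $j^{-\rho}\Lambda(\rho)$. Optimising in $\rho$, we get
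\begin{equation}
s_j^2(T_N)\leq\Phi_\sigma(N/j),\quad1\leq j\leq N.
\label{upper}
\end{equation}

\subsection{Reduction of the lower bound to $j=1$}
\begin{lemma}\label{lma.copies}
Let $c>0$. Suppose that $\norm{A_x}\geq(c-o(1))x^\rho\Lambda(\rho)$ as $x\to\infty$, for some positive $\rho=\rho(x)\ll(\log x)^{-1/2}$. Then
$$
s_j^2(T_N)\geq(c-o(1))\Phi_\sigma(N/j),\quad N/j\to\infty.
$$
\end{lemma}
\begin{proof}
Put $X=N/j$, $x=X/\log^4X$ and $K=N/x=j\log^4X$. Since $(X/x)^\rho\to1$, it is enough to show that $s_j(T_N)\geq(1-o(1))\norm{T_x}$. Take unit vectors $v,w$ with $\jap{T_xv,w}=\norm{T_x}$. We choose a set $\calB$ of $j$ integers up to $K$, none dividing another.

If $j>X^2$, let $\calB$ consist of $x$-rough integers in $(K/2,K]$. There are $\gg K/\log x$ of these, since $K\geq x^2$; see \cite[Chapter III.6]{T}.

If $j\leq X^2$, there are $\gg j\log^3X$ primes up to $K$. Give the prime $p$ the weight $\sum_{p|n}(\abs{v_n}^2+\abs{w_n}^2)$. The total weight of all primes is $O(\log X)$. Let $\calB$ consist of the $j$ lightest primes up to $K$; their total weight is $O(\log^{-2}X)$.

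In either case, set to zero those coordinates of $v$ and $w$ whose indices have a common factor with an element of $\calB$. The new vectors satisfy $\jap{T_xv,w}=(1+o(1))\norm{T_x}$. For $b\in\calB$, let $v^{(b)}$, $w^{(b)}$ be their images under $e_n\mapsto e_{bn}$; these are supported in $[1,N]$. If $b,b'\in\calB$ and $m,n$ are surviving indices, then $bm|b'n$ implies $b=b'$. So $\{v^{(b)}\}$ and $\{w^{(b)}\}$ are orthogonal families of vectors of norm at most $1$, and
$$
\jap{T_Nv^{(b)},w^{(b')}}=\delta_{b,b'}\jap{T_xv,w}.
$$
It follows that $s_j(T_N)\geq\abs{\jap{T_xv,w}}$.
\end{proof}

To verify the hypothesis of the lemma we use the following test vectors. Given $y$ and a bounded compactly supported function $g\geq0$, define $v$ on the $y$-smooth integers $n=\prod p^{k_p}$ by
\begin{equation}
v_n=g(\rho\log n)\prod_{p\leq y}\omega_p(k_p).
\label{v}
\end{equation}
With $\Sigma=\sum_{p\leq y}Y_p$ and $\Sigma'=\sum_{p\leq y}Y_p'$, the definitions give
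\begin{equation}
\norm v^2=\bbE g(\Sigma)^2,\qquad
\jap{Av,v}=\Lambda_{\leq y}(\rho)\,\bbE\bigl[e^{(\Sigma+\Sigma')/2}g(\Sigma)g(\Sigma')\bigr].
\label{test}
\end{equation}

\subsection{Proof of Theorems~\ref{thm1} and \ref{thm2} for $\sigma>\frac12$}
Fix $\eps>0$ and choose $\rho$ by \eqref{saddle}. Take $y$ so large that $\sum_{p>y}(\bbE Y_p+\log\Lambda_p)\leq\rho$. Then $\bbE\Sigma=\rho\log x-\eps+o(1)$. Since $\sum_pp^{-2\sigma}<\infty$, Lemma~\ref{lma.mom} and dominated convergence give $\Var\Sigma\to0$. Let $g$ be the indicator of $[\rho\log x-2\eps,\rho\log x]$. Then $g(\Sigma)=g(\Sigma')=1$ with probability $1-o(1)$, and $v$ is supported in $[1,x]$. By \eqref{test},
$$
\norm{A_x}\geq(e^{-2\eps}-o(1))x^\rho\Lambda(\rho).
$$
Now apply Lemma~\ref{lma.copies}, let $\eps\to0$ and compare with \eqref{upper}. \qed

\subsection{Closed paths}
The next lemma serves to estimate traces of powers. Consider a cycle with $k\geq3$ vertices $i\in\bbZ/k\bbZ$. An \emph{arc} $\alpha$ is a non-empty connected subgraph other than the whole cycle, and $\abs\alpha$ is its number of vertices. There are $k$ arcs of each of the sizes $1,\dots,k$.

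\begin{lemma}\label{lma.arcs}
Label the vertex $i$ by $n_i\in\bbN$ and the edge $\{i,i+1\}$ by a common divisor $d_i$ of $n_i$ and $n_{i+1}$. Then there are $b,c_\alpha\in\bbN$ such that the label of every vertex and of every edge equals $b$ times the product of $c_\alpha$ over the arcs containing it. In particular, $b$ and $(c_\alpha)$ determine the labelling, and
$$
\prod_i\frac{d_i}{n_i}=\prod_\alpha\frac1{c_\alpha}.
$$
\end{lemma}
\begin{proof}
For each prime power $p^l$, the vertices and edges with labels divisible by $p^l$ form a subgraph. If it is the whole cycle, put a factor $p$ into $b$. Otherwise put a factor $p$ into $c_\alpha$ for each of its components $\alpha$. The last identity holds because an arc has one more vertex than it has edges.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1} for $\sigma<\frac12$}\label{sec.left}
Here $T_N$ is the matrix \eqref{T}, extended by zeros, $\rho=1-2\sigma$ and $E=E(\sigma,1)$. Put $\Delta=\rho N^{-\rho}T_N^*T_N-E$. Fix an even $k\geq4$ with $k\rho>2$, and let $\delta=1/(2k)$. We claim that
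\begin{equation}
s_i(\Delta)\ll(i/N)^\delta i^{-\rho},\quad i\geq1,
\label{Delta}
\end{equation}
with a constant depending only on $\sigma$ and $k$.

As in \cite{H2,HP}, direct multiplication gives
$$
[\Delta]_{n,m}=[E]_{n,m}\Bigl(\rho x^{-\rho}\sum_{l\leq x}l^{-2\sigma}-1\Bigr),\qquad x=\frac N{[n,m]}.
$$
The bracket is $O(x^{-\delta})$ for all $x>0$. With $\rho'=\rho-\delta$, this means that
$$
\abs{[\Delta]_{n,m}}\ll N^{-\delta}(nm)^{-\rho'/2}\Bigl(\frac{(n,m)}{\sqrt{nm}}\Bigr)^{1-\delta}.
$$
Let $\Delta_J$ be the restriction of $\Delta$ to the indices $n,m\geq J$. Expand $\Tr\Delta_J^k$ and apply Lemma~\ref{lma.arcs} with $d_i=(n_i,n_{i+1})$. The geometric mean of the $n_i$ is $bw$, where $w=\prod c_\alpha^{\abs\alpha/k}$. Since $k\rho'>1$, we obtain
\begin{align*}
\Tr\Delta_J^k&\ll N^{-\delta k}\sum_{(c_\alpha)}\prod_\alpha c_\alpha^{-1+\delta}\sum_{b\geq J/w}(bw)^{-k\rho'}\\
&\ll N^{-\delta k}J^{1-k\rho'}\prod_\alpha\zeta\bigl(1-\delta+\abs\alpha/k\bigr).
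\end{align*}
The product is finite because $\delta<1/k$. Hence $s_J(\Delta_J)\ll N^{-\delta}J^{-\rho'}$. Since $\Delta-\Delta_J$ has rank at most $2J-2$, the same bound holds for $s_{3J-2}(\Delta)$, and \eqref{Delta} follows.

By Weyl's inequalities, for $1\leq i\leq j$,
$$
\lambda_{j+i-1}(E)-s_i(\Delta)\leq\rho N^{-\rho}s_j^2(T_N)\leq\lambda_{j-i+1}(E)+s_i(\Delta).
$$
Take $i=\lceil\eps j\rceil$ with $\eps=(j/N)^{\delta/(2\rho)}\to0$. By \eqref{Delta} and \eqref{HP}, we have $s_i(\Delta)=o(\lambda_j(E))$. Also $\lambda_{j\pm(i-1)}(E)\sim\lambda_j(E)$, because either $i=1$, or $j>1/\eps$ and \eqref{HP} applies. This proves part (iii). \qed

Since $\delta$ in \eqref{Delta} can be arbitrarily small, we also obtain the following statement. It was proved in \cite[Theorem 2.1]{HP} for even integers $q$ and conjectured there in general.

\begin{corollary}\label{cr.schatten}
Let $\sigma<\frac12$ and $\rho=1-2\sigma$. Then $\rho N^{-\rho}T_N^*T_N\to E(\sigma,1)$ in $\bS_q$ for every real $q>1/\rho$.
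\end{corollary}

\subsection{The size of $\Phi_\sigma$ in the critical strip}\label{sec.size}
For $a>0$, let $\phi(a)$ be the largest eigenvalue of $S+S^*-a\calN$.

\begin{corollary}
Let $\frac12<\sigma<1$ and $C_\sigma=\int_0^\infty z^{-\sigma}\phi(z^\sigma)dz$. As $X=N/j\to\infty$,
$$
\log s_j(T_N)\sim\frac{C_\sigma^{\sigma}}{2\sigma^\sigma(1-\sigma)^{1-\sigma}}\,\frac{(\log X)^{1-\sigma}}{\log\log X}.
$$
\end{corollary}
\begin{proof}
The number $\Lambda_p$ is the supremum of $\jap{A_pv,v}/\jap{e^Hv,v}$ over finitely supported $v$, and $A_p=I+r(S+S^*)+O(r^2)$. From $e^H\geq I+H$ we get $\Lambda_p\leq1+r\phi(u/r)+O(r^2)$. Fixed vectors $v$ give the matching lower bound. Thus $\log\Lambda_p=r(\phi(u/r)+o(1))$ as $r\to0$, uniformly for $u/r$ in compact subsets of $(0,\infty)$. By Lemma~\ref{lma.top} and the bound $\Lambda_p=1+O(r)$, we also have $\log\Lambda_p\ll\min\{r,r^2/u\}$ for $\rho\leq1$.

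Define $P$ by $\rho P^\sigma\log P=1$. The last bound controls the primes with $p/P$ small or large, and for the others we use the prime number theorem. This gives $\log\Lambda(\rho)\sim C_\sigma P^{1-\sigma}/\log P$ as $\rho\to0$. It remains to minimise
$$
\rho\log X+\log\Lambda(\rho)=\frac{P^{-\sigma}\log X+(C_\sigma+o(1))P^{1-\sigma}}{\log P}.
$$
The minimum is attained asymptotically at $P=\sigma\log X/((1-\sigma)C_\sigma)$, and Theorem~\ref{thm1}(i) gives the claim.
\end{proof}

\section{Spectral analysis of $T_N$ on the critical line}\label{sec.5}

Throughout this section $\sigma=\frac12$.

\subsection{The constant $c_*$}
Consider the measures on $[0,\infty)$
$$
\nu_y=\sum_{c\ y\text{-rough}}\frac1c\,\delta_{\log c/\log y},\qquad
\nu=\delta_0+\sum_{m=1}^\infty\frac1{m!}\Bigl(\mathbf 1_{[1,\infty)}(w)\frac{dw}w\Bigr)^{*m}.
$$
Away from zero, the density of $\nu$ is Buchstab's function. A $y$-rough integer up to $y^t$ has at most $t$ prime factors, and the non-squarefree ones have total mass $O_t(1/y)$. So by Mertens' theorem, $\nu_y(J)\to\nu(J)$ as $y\to\infty$ for every bounded interval $J$.

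Attach a variable $w_\alpha\geq0$ to every non-empty interval $\alpha$ of $\{1,\dots,k\}$. For $t\geq0$ define
$$
V_k(t)=\Bigl(\bigotimes_\alpha\nu\Bigr)\Bigl\{(w_\alpha):\sum_{\alpha\ni i}w_\alpha\leq t\ \text{ for }1\leq i\leq k\Bigr\},\qquad
R(t)=\sup_{k\geq1}V_k(t)^{1/(k+1)}.
$$
For $\eta>0$ put
\begin{equation}
\begin{gathered}
\vartheta(\eta)=\int_\eta^\infty\frac{du}{u(e^u-1)},\qquad\beta(\eta)=\sup_{t\geq0}e^{-\eta t}R(t),\\
\gamma(\eta)=e^{-\vartheta(\eta)}\beta(\eta),\qquad c_*=\inf_{\eta>0}\gamma(\eta).
\end{gathered}
\label{cstar}
\end{equation}

Clearly $R=1$ on $[0,1]$, so $\beta(\eta)\geq1$ and $\gamma(\eta)>0$. On the set defining $V_k(t)$ we have $\sum\abs\alpha w_\alpha\leq kt$, and there are at most $k$ intervals of each size. Hence
$$
V_k(t)\leq e^{\eta kt}\prod_\alpha\exp\Bigl(\int_1^\infty e^{-\eta\abs\alpha w}\frac{dw}w\Bigr)\leq e^{k(\eta t+\vartheta(\eta))}.
$$
Thus $R(t)\leq e^{\eta t+\vartheta(\eta)}$, and $\beta(\eta)$ is finite. The case $\eta=1$ of this bound shows that $\beta(\eta)=1$ for $\eta\geq1+\vartheta(1)$. Therefore $c_*<1$.

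The function $\vartheta$ enters through Lemma~\ref{lma.top} and Mertens' theorem: for fixed $\eta$,
\begin{equation}
\log\frac{\Lambda(\rho)}{\Lambda_{\leq y}(\rho)}=(1+o(1))\sum_{p>y}\frac1{p(p^\rho-1)}\to\vartheta(\eta),\qquad y=e^{\eta/\rho},\quad\rho\to0.
\label{tail}
\end{equation}

\subsection{The large primes}
Let $A_x^{>y}$ be the submatrix of $A$ indexed by the $y$-rough integers up to $x$. For $y$-smooth $a,a'$ and $y$-rough $b,b'$ we have
\begin{equation}
[A]_{ab,a'b'}=[A]_{a,a'}[A]_{b,b'}.
\label{split}
\end{equation}

\begin{lemma}\label{lma.R1}
For each $t\geq0$ we have $\liminf_{y\to\infty}\norm{A^{>y}_{y^t}}\geq R(t)$.
\end{lemma}
\begin{proof}
The case $t=0$ is trivial. Fix $t>0$ and $k$. Let $c_\alpha$ be squarefree, pairwise coprime, $y$-rough integers indexed by the intervals of $\{1,\dots,k\}$, such that all the numbers $n_i=\prod_{\alpha\ni i}c_\alpha$ are at most $y^t$. Different tuples give different paths $1,n_1,\dots,n_k,1$. For squarefree $n,m$ we have $[A]_{n,m}\geq(n,m)/\sqrt{nm}$, so the product of the entries of $A$ along such a path is at least $\prod c_\alpha^{-1}$. Hence
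$$
\norm{A^{>y}_{y^t}}^{k+1}\geq\bigl[(A^{>y}_{y^t})^{k+1}\bigr]_{1,1}\geq\sum_{(c_\alpha)}\prod_\alpha\frac1{c_\alpha}.
$$
Dropping the squarefree and coprimality conditions changes the sum by $O_{k,t}(1/y)$. The hyperplanes $\sum_{\alpha\ni i}w_\alpha=t$ are null for $\bigotimes\nu$, so the sum tends to $V_k(t)$.
\end{proof}

In the converse direction, the length of the paths has to grow with $y$.

\begin{lemma}\label{lma.R2}
Fix $\eta>0$ and let $y=e^{\eta k}$. As $k\to\infty$, uniformly in $x\geq1$,
$$
\Tr(A_x^{>y})^k\leq(\beta(\eta)+o(1))^k\,x.
$$
\end{lemma}
\begin{proof}
\emph{Step 1.} For both choices of $t_p$, the entries of $A$ are bounded by the divisor sum in \eqref{A}. So the trace is at most the sum of $\prod d_i/n_i$ over the labellings of Lemma~\ref{lma.arcs} with $y$-rough $n_i\leq x$. By that lemma,
\begin{equation}
\Tr(A_x^{>y})^k\leq\sum_{b\leq x}Z(x/b),\qquad
Z(y^t):=\Bigl(\bigotimes_\alpha\nu_y\Bigr)\Bigl\{\sum_{\alpha\ni i}w_\alpha\leq t\ \text{ for all }i\Bigr\},
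\label{Z}
\end{equation}
where $\alpha$ now runs over the arcs of the cycle.

\emph{Step 2: large $t$.} The constraints imply $\prod c_\alpha^{\abs\alpha/(2k)}\leq y^{t/2}$, where $c_\alpha=y^{w_\alpha}$. Therefore
$$
Z(y^t)\leq y^{t/2}\prod_\alpha\prod_{p>y}\bigl(1-p^{-1-\abs\alpha/(2k)}\bigr)^{-1}
\leq y^{t/2}\exp\Bigl(\sum_{p>y}\frac{2k}{p(p^{1/(2k)}-1)}\Bigr).
$$
The sum in the exponent is $\ll k^2/\log y=k/\eta$. So there is $t_0=t_0(\eta)$ such that $Z(y^t)\leq y^{3t/4}$ for $t\geq t_0$.

\emph{Step 3: $t\leq t_0$.} Every non-zero $w_\alpha$ exceeds $1$. Hence each vertex lies on at most $t_0$ arcs with $w_\alpha\neq0$, and there are at most $kt_0$ such arcs in all. The possible values of the variables attached to the arcs through the vertex $k$ have total mass at most
$$
\bigl(1+k^2\nu_y((0,t_0])\bigr)^{t_0}=k^{O_\eta(1)}.
$$
Deleting these variables only relaxes the constraints. The remaining arcs are the intervals of $\{1,\dots,k-1\}$.

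Fix $\eps>0$ and cover $(1,t_0]$ by the intervals $J=(1+m\eps,1+(m+1)\eps]$. For large $k$, each of them satisfies $\nu_y(J)\leq(1+\eps)\nu(J)$, while $\nu_y(\{0\})=\nu(\{0\})$. Moving a non-zero $w_\alpha$ within its interval multiplies it by at most $1+\eps$. Comparing the two product measures cell by cell, we find
$$
Z(y^t)\leq k^{O_\eta(1)}(1+\eps)^{kt_0}V_{k-1}((1+\eps)t).
$$
By the definitions of $R$ and $\beta$,
$$
V_{k-1}((1+\eps)t)\leq R((1+\eps)t)^k\leq\beta(\eta)^ke^{\eps\eta kt_0}y^t.
$$
As $\eps$ is arbitrary, $Z(y^t)\leq(\beta(\eta)+o(1))^ky^t$ uniformly in $0\leq t\leq t_0$.

\emph{Step 4.} In \eqref{Z}, the terms with $x/b>y^{t_0}$ contribute at most $\sum_{b\leq x}(x/b)^{3/4}\leq4x$. The others contribute at most $(\beta(\eta)+o(1))^k(1+t_0\eta k)x$. Since $\beta(\eta)\geq1$, the lemma follows.
\end{proof}

\subsection{The upper bound}
\begin{lemma}\label{lma.up}
For every $\eta>0$ we have $s_j^2(T_N)\leq(\gamma(\eta)+o(1))\Phi_{1/2}(N/j)$ as $N/j\to\infty$.
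\end{lemma}
\begin{proof}
Put $X=N/j$ and choose $\rho_0$ with $X^{\rho_0}\Lambda(\rho_0)\sim\Phi_{1/2}(X)$. Since $\Lambda\geq1$ and $\Phi_{1/2}(X)=X^{o(1)}$, we have $\rho_0\to0$. Let $k=\lceil1/\rho_0\rceil$ and $\rho=1/k$. Then $0\leq\rho_0-\rho\leq\rho_0^2$, so \eqref{M} and the identity $(\log\Lambda)'=-M$ give
\begin{equation}
X^{1/k}\Lambda(\rho)\sim\Phi_{1/2}(X).
\label{k}
\end{equation}

Let $y=e^{\eta k}$ and $C=A_N^{>y}$, and let $P_x$ be the projection onto the indices up to $x$. By \eqref{split},
$$
\Tr A_N^k=\sum_{\substack{a_1,\dots,a_k\leq N\\ y\text{-smooth}}}\Bigl(\prod_{i\in\bbZ/k\bbZ}[A]_{a_i,a_{i+1}}\Bigr)\Tr\bigl(P_{N/a_1}C\cdots P_{N/a_k}C\bigr).
$$
The last trace equals the trace of the product of the positive operators $C^{1/2}P_{N/a_i}C^{1/2}$, which have the same non-zero eigenvalues as $A^{>y}_{N/a_i}$. By H\"older's inequality in $\bS_k$ and Lemma~\ref{lma.R2}, it is at most
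$$
\prod_i\bigl(\Tr(A^{>y}_{N/a_i})^k\bigr)^{1/k}\leq(\beta(\eta)+o(1))^kN\prod_ia_i^{-\rho}.
$$
The entries of $A$ are non-negative, so we may now drop the conditions $a_i\leq N$. By Lemma~\ref{lma.ev} and the relation $k\rho=1$,
$$
\sum_{a_1,\dots,a_k}\prod_ia_i^{-\rho}[A]_{a_i,a_{i+1}}=\prod_{p\leq y}\Tr B_p^k\leq\Lambda_{\leq y}(\rho)^k\prod_{p\leq y}\Bigl(1-\frac1p\Bigr)^{-1}\ll_\eta k\,\Lambda_{\leq y}(\rho)^k.
$$
In view of \eqref{tail}, we arrive at
$$
j\,s_j^{2k}(T_N)\leq\Tr A_N^k\leq N(\gamma(\eta)+o(1))^k\Lambda(\rho)^k.
$$
Taking $k$th roots and using \eqref{k} completes the proof.
\end{proof}

\subsection{The lower bound}
\begin{lemma}\label{lma.low}
There is an absolute constant $C$ such that for every $0<\eta\leq1$,
$$
\liminf_{N/j\to\infty}\frac{s_j^2(T_N)}{\Phi_{1/2}(N/j)}\geq(1-C\eta^{1/3})\gamma(\eta).
$$
\end{lemma}
\begin{proof}
Fix $t\geq0$ and put $h=\eta^{1/3}$. For large $x$, choose $\rho$ by \eqref{saddle} with $\eps=1$, and let $y=e^{\eta/\rho}$. Below, $x$ is large in terms of $\eta$ and $t$, and implied constants without subscripts are absolute.

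\emph{Step 1: the distribution of $\Sigma=\sum_{p\leq y}Y_p$.} Since $\rho\sum_{p\leq y}p^{-1}\log p\ll\eta$, Lemma~\ref{lma.mom} gives
\begin{equation}
\sum_{p\leq y}\bbE Y_p^3\ll1,\qquad\sum_{p\leq y}\bbE(Y_p-Y_p')^2\ll\eta,\qquad\sum_{p>y}\bbE Y_p\ll\frac1\eta.
\label{sums}
\end{equation}
In particular, $\bbE\Sigma=\rho\log x+O_\eta(1)$. Let $D^2=\Var\Sigma$. Lemma~\ref{lma.top} applies to the primes $\rho^{-3}\leq p\leq y$ and shows that
$$
D^2\gg\sum_{\rho^{-3}\leq p\leq y}\frac1p\to\infty.
$$
By the Berry--Esseen theorem and \eqref{sums}, the distribution function of $\Sigma$ differs by $O(D^{-3})$ from the normal one with the same mean and variance. The same holds for each $\Sigma-Y_p$, whose variance is $D^2+O(1)$.

Put $s=\rho\log x-\eta t$, and let $g$ be the tent function of height $1$ supported on $[s-2h,s]$. Since $s-\bbE\Sigma=o(D)$, we obtain
\begin{equation}
\bbE g(\Sigma)^2\gg h/D,\qquad\bbP(\Sigma-Y_p\in J)\ll h/D
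\label{local}
\end{equation}
for all $p\leq y$ and all intervals $J$ of length $2h$.

\emph{Step 2: the cost of localisation.} Define $v$ by \eqref{v}. Let $Q_p=B_p/\Lambda_p$ act on the $p$th factor of $\bigotimes_{p\leq y}\ell^2(\bbZ_+)$. With $W=\Sigma-Y_p$, which is independent of $(Y_p,Y_p')$, we have
$$
\jap{(I-Q_p)v,v}=\tfrac12\bbE\bigl(g(W+Y_p)-g(W+Y_p')\bigr)^2.
$$
Given $Y_p$ and $Y_p'$, the difference on the right is at most $\abs{Y_p-Y_p'}/h$ in absolute value. It vanishes unless $W$ lies in one of two intervals of length $2h$. By \eqref{local},
$$
\jap{(I-Q_p)v,v}\ll h^{-2}\,\bbE(Y_p-Y_p')^2\,\norm v^2.
$$
The $Q_p$ are commuting positive contractions, so $I-\prod Q_p\leq\sum(I-Q_p)$. Using \eqref{sums} and $\eta h^{-2}=h$, we get
$$
\bbE[g(\Sigma)g(\Sigma')]=\Bigl\langle\prod_{p\leq y}Q_p\,v,v\Bigr\rangle\geq(1-O(h))\norm v^2.
$$
On the support of $g(\Sigma)g(\Sigma')$ we have $\Sigma,\Sigma'\geq s-2h$. So \eqref{test} gives
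$$
\jap{Av,v}\geq(1-O(h))e^{-\eta t}x^\rho\Lambda_{\leq y}(\rho)\norm v^2.
$$

\emph{Step 3: adding the large primes.} The vector $v$ is supported on the $y$-smooth integers up to $e^{s/\rho}=x/y^t$. Its tensor product with a top eigenvector of $A^{>y}_{y^t}$ is therefore supported in $[1,x]$. By \eqref{split}, Lemma~\ref{lma.R1} and \eqref{tail},
$$
\norm{A_x}\geq\bigl((1-Ch)e^{-\vartheta(\eta)}e^{-\eta t}R(t)-o(1)\bigr)x^\rho\Lambda(\rho).
$$
We may assume $Ch<1$. Apply Lemma~\ref{lma.copies} and then take the supremum over $t$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm1} and \ref{thm2} for $\sigma=\frac12$}
By Lemmas~\ref{lma.up} and \ref{lma.low}, for every $0<\eta\leq1$,
$$
(1-C\eta^{1/3})\gamma(\eta)\leq\liminf_{N/j\to\infty}\frac{s_j^2(T_N)}{\Phi_{1/2}(N/j)}\leq\limsup_{N/j\to\infty}\frac{s_j^2(T_N)}{\Phi_{1/2}(N/j)}\leq c_*\leq\gamma(\eta).
$$
One small value of $\eta$ shows that $c_*>0$, and we have already seen that $c_*<1$. Letting $\eta\to0$, we conclude that the ratio tends to $c_*$. We also obtain $\gamma(\eta)=c_*(1+O(\eta^{1/3}))$ as $\eta\to0$. \qed

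\end{document}
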